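\documentclass{article}
\usepackage{a4wide, amsmath, amsthm, amssymb}

\theoremstyle{plain}
\newtheorem{Theorem}{\sc Theorem}[section]
\newtheorem{Proposition}[Theorem]{\sc Proposition}
\newtheorem{Lemma}[Theorem]{\sc Lemma}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\bA}{{\mathbf A}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fX}{{\mathfrak X}}
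\newcommand{\Nreg}{N_{\CC}^{\rm reg}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\dist}{dist}
\newcommand{\cEnd}{{\mathcal E}nd}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Bridgeland stability conditions on symplectic resolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct Bridgeland stability conditions on an arbitrary conical symplectic resolution for every complexified ample class, with no restriction on the volume. They continue across the walls of the ample cone to a Galois covering of the complement of a periodic hyperplane arrangement, and the deck transformations come from autoequivalences. This extends to all dimensions the picture known for rational double points.
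\end{abstract}

\section*{Introduction}

Let $\pi: X\to Y$ be a conical symplectic resolution over $\CC$. This means that $X$ is a smooth symplectic variety, $Y=\Spec H^0(X,\cO_X)$, the morphism $\pi$ is projective and birational, and $\Gm$ acts on $X$ so that the symplectic form has weight $\ell>0$ and $Y$ is contracted to a point $0$. In dimension two these are the minimal resolutions of rational double points. In higher dimension they include cotangent bundles of flag varieties, Slodowy varieties, Hilbert schemes of points on the above surfaces, and smooth hypertoric and Nakajima quiver varieties.

Let $D(X)$ be the bounded derived category of coherent sheaves on $X$ supported on $F=\pi^{-1}(0)$, and let $N=\Pic X$. To a class $z=B+iH\in N_{\CC}$ we attach the charge
$$Z_z(E)=-\int_X e^{-z}\,\ch(E)\sqrt{\td X},\qquad E\in D(X).$$
We write $\Stab(X)$ for the space of stability conditions on $D(X)$ with the full support property, i.e., the support property with respect to $K_0(D(X))$ modulo the kernel of its Euler pairing with $K_0(X)$.

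On surfaces, stability conditions come from Bogomolov's inequality. Langer \cite{La} extended this construction to normal surfaces, at the cost of a correction term in the charge, and showed that rational double points do not contribute to this term. In higher dimension stability conditions exist by the work of C.~Li \cite{Li} and its extension \cite{LLL}, but these constructions require $H$ to be large. The sharp Bogomolov type inequality that would remove this restriction already fails on threefolds \cite{Sch}. Our first result says that no restriction is needed for the higher dimensional analogues of rational double points.

\begin{Theorem}\label{main}
Let $X$ be a conical symplectic resolution. For every $z=B+iH\in N_\CC$ with $H$ ample there exists $\sigma_z\in\Stab(X)$ with charge $Z_z$, for which all $\cO_x$, $x\in F$, are stable of phase $1$. It depends continuously on $z$, and $\sigma_{z+L}=\sigma_z\otimes L$ for $L\in N$. There is a constant $c$, independent of $z$, such that every $\sigma_z$-semistable object $E$ satisfies
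$$\left|\int_X H\, e^{-z}\ch(E)\sqrt{\td X}\right|\le c\,|Z_z(E)|.$$
\end{Theorem}

The second result describes what happens when $H$ leaves the ample cone. By Namikawa \cite{Na}, finitely many rational hyperplanes $\alpha^{\perp}$, called walls, cut $N_\RR$ into chambers, and every chamber $C$ is the ample cone of a conical symplectic resolution $X_C\to Y$.

\begin{Theorem}\label{main2}
There exists an $N$-invariant, locally finite set $\cH$ of hyperplanes $\{\alpha(z)=b\}$ in $N_\CC$, with $\alpha\in N^\vee$ defining a wall and $b\in\QQ$, that has the following properties. Let $\Nreg$ be its complement, and let $\Omega$ be the connected component of
$$\{\sigma\in\Stab(X):\ \hbox{the charge of $\sigma$ is $Z_z$ for some $z\in\Nreg$}\}$$
containing the stability conditions $\sigma_z$.
\begin{enumerate}
\item The map $\Omega\to \Nreg/N$ is a Galois covering, and all its deck transformations are induced by autoequivalences of $D(X)$.
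\item A point of $\Omega$ with $\Im z\in C$ is the image, under an equivalence $D(X_C)\simeq D(X)$, of the stability condition $\sigma_z$ on $X_C$.
\item A point of $\Omega$ with $z$ real has a heart of finite length.
\end{enumerate}
\end{Theorem}

Note that $Z_z$ determines $z$, since curves in $F$ separate the points of $N_\CC$.

For surfaces Theorem \ref{main2} follows from Bridgeland's work \cite{Br2}. For Slodowy varieties Anno, Bezrukavnikov and Mirkovi\'c \cite{ABM} used modular representations of Lie algebras to construct a submanifold of the stability space on which the affine braid group acts by deck transformations. They also recorded a conjecture of Bezrukavnikov and Okounkov, which predicts a real version of this structure for all symplectic resolutions and relates it to quantum cohomology. Theorem \ref{main2} establishes the holomorphic version of this structure. We do not identify $\cH$ with the singularities of the quantum connection, and we do not prove that $\Omega$ is simply connected.

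The proofs go through characteristic $p$. There a quantization of $X$ is an Azumaya algebra over the Frobenius twist of $X$, and it splits near $F$. This phenomenon was discovered in general by Bezrukavnikov and Kaledin \cite{BK}, and Kaledin \cite{Ka} used it to construct tilting bundles and derived equivalences. We use it to view $D(X)$ as the generic fibre of a deformation of itself. Stability conditions pass from a special fibre to the generic one, and here this operation replaces the charge $Z_{pz}$ by $Z_z$. So Li's stability conditions of large volume give stability conditions of arbitrarily small volume. The factor $\sqrt{\td X}$ appears because the operation preserves it.

Section 1 collects general lemmas and the known facts that we use. In Section 2 we treat large volume, with estimates independent of $p$. Section 3 deals with quantizations. We prove Theorem \ref{main} in Section 4. In Section 5 we produce hearts of finite length, and in Section 6 we prove Theorem \ref{main2}.

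\subsection*{Notation.}

We set $\dim X=2d$ and $\rho=\operatorname{rk}N$. We assume $\rho>0$, since otherwise $F$ is a point. All functors are derived, $h^*(E)$ is the total dimension of the hypercohomology of $E$, and $\HH$ is the upper half-plane. Weights are normalized so that regular functions on $X$ have non-negative weights.

\section{Preliminaries}

\subsection{Stability conditions}\label{basics}

All stability conditions $\sigma=(Z,\cP)$ satisfy the support property with respect to a homomorphism $v$ from the Grothendieck group to a lattice in a normed space. We write $\phi^\pm(E)$ for the extremal phases of $E$ and $m(E)$ for its mass. The support property says that
$$\kappa(\sigma)=\sup_{E\neq0}\|v(E)\|/m(E)$$
is finite. It implies that only finitely many real numbers below a given bound occur as masses. Mass is subadditive in exact triangles \cite{Ik}. Let $\dist(\sigma,\sigma')$ be the supremum of $|\phi^\pm(E)-\phi'^\pm(E)|$ and $|\log (m(E)/m'(E))|$ over all $E\ne0$. Then $\log\kappa$ is $1$-Lipschitz. In particular, the support property for a finer lattice propagates along connected families.

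We use Bridgeland's deformation theorem \cite[Sections 6--8]{Br1} in the following form. There are absolute constants $\delta_0,c_0>0$ with this property. If $Z'$ factors through $v$ and $|Z'-Z|\le\delta|Z|$ on $\sigma$-semistable objects, where $\delta\le\delta_0$, then there is a unique $\sigma'$ with charge $Z'$ and $\dist(\sigma,\sigma')\le c_0\delta$, and it varies continuously. We use two consequences without further comment.
\begin{itemize}
\item Two continuous families over a connected space that have the same charges and agree at one point agree everywhere.
\item If $|dZ/dt|\le a|Z|$ on semistable objects along a path parametrized by $[0,1]$, then its ends are at distance at most $c_0a$.
\end{itemize}

\begin{Lemma}\label{maximum}
Let $\sigma_\zeta$ be a continuous family over a closed disc, with charges holomorphic in $\zeta$. Then $\kappa(\sigma_\zeta)$ attains its maximum on the boundary.
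\end{Lemma}

\begin{proof}
Suppose that $\kappa<c$ on the boundary and $\kappa>c$ somewhere. Consider the pairs $(E,\zeta)$ with $E$ semistable for $\sigma_\zeta$ and $\|v(E)\|\ge c|Z_\zeta(E)|$. We claim that $|Z_\zeta(E)|$ attains its minimum on them. As $\kappa$ is bounded, there is a minimizing sequence with $v(E_j)$ constant and $\zeta_j\to\zeta$. The $\sigma_\zeta$-masses of $E_j$ converge to $|Z_\zeta(E_j)|$, so they are eventually equal to this number. The $\sigma_\zeta$-phases of $E_j$ lie in short intervals, so $E_j$ is $\sigma_\zeta$-semistable for large $j$. This proves the claim.

In a minimal pair $\zeta$ is an interior point. Also $E$ is stable, since otherwise one of its stable factors would give a smaller pair. So $E$ is stable near $\zeta$ and $|Z(E)|$ has a local minimum at $\zeta$. Hence $Z(E)$ is constant on the disc. Every point at which $E$ is semistable then gives a minimal pair. The set of these points is therefore open and closed, and it misses the boundary, which is absurd.
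\end{proof}

For a smooth quasi-projective scheme $U$ over an algebraically closed field and a projective closed subset $G\subset U$, let $D_G(U)$ be the bounded derived category of coherent sheaves supported on $G$.

\begin{Lemma}\label{induce}
Let $g:U'\to U$ be an affine morphism of such schemes. Let $G'\subset g^{-1}(G)$ be a projective subset cut out by global functions on $U'$. Let $\sigma$ be a stability condition on $D_G(U)$ such that $-\otimes g_*\cO_{U'}$ preserves the cocomplete aisles generated by $\cP(>\phi)$, $\phi\in\RR$. Then the objects $E$ with $g_*E$ semistable define a stability condition on $D_{G'}(U')$.
\end{Lemma}

\begin{proof}
By \cite[Theorem 2.1.2]{Po} (see also \cite[Appendix A]{LLL}), quasi-coherent complexes supported on $g^{-1}(G)$ carry, for each $\phi$, a t-structure for which the conservative functor $g_*$ is t-exact. A truncation of $E\in D_{G'}(U')$ has bounded coherent direct image, so it is bounded and coherent. By functoriality it is killed by the global functions that kill $E$, so it is supported on $G'$.
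\end{proof}

The next lemma is in the spirit of the uniqueness theorem of \cite{LMPSZ} for products of curves.

\begin{Lemma}\label{unique}
Let $L$ be the square of a very ample line bundle on $U$. Let $\sigma,\sigma'$ be stability conditions on $D_G(U)$ with the same charge. Assume that for both of them tensoring by $L$ changes $\phi^\pm$ by at most $1$, and all $\cO_x$, $x\in G$, have phases in $(0,2)$. Then $\sigma=\sigma'$.
\end{Lemma}

\begin{proof}
We use induction on $\dim U$, the case of dimension $0$ being clear. The Koszul complex of a generating set of sections shows that $E$ is an extension of copies of $E\otimes L^j[1-j]$, $j\geq 1$. Hence $\phi^+(E)\le\phi^+(E\otimes L)$. So for a smooth divisor $\Delta\in|L|$ the object $E_\Delta=E\otimes\cO_\Delta$ has phases in $[\phi^-(E),\phi^+(E)+1]$. The same holds for $\sigma'$. By Lemma \ref{induce} both stability conditions restrict to $\Delta$, and by induction the restrictions agree.

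Let $E$ be $\sigma$-semistable of phase $\phi$. Let $E'\to E$ be its first Harder--Narasimhan factor for $\sigma'$, of phase $a$, and let $E''$ be the cone. Since $L$ is $2$-jet ample, there is a smooth $\Delta$ through a given point of the support of $E'$. Then $E'_\Delta\neq0$ has $\sigma'$-phases $\ge a$. It is an extension of $E''_\Delta[-1]$, whose $\sigma'$-phases are $<a$, and of $E_\Delta$, whose $\sigma'$-phases are $\le\phi+1$. So $a\le\phi+1$. By symmetry $|\phi^+-\phi'^+|\le1$ on all objects, and then also $|\phi^--\phi'^-|\le1$.

Suppose that $a>\phi$. Then $E''[-1]$ and $E$ have $\sigma$-phases $<a$, so $E'\in\cP[a-1,a)$. This is impossible, as $Z(E')\in\RR_{>0}e^{i\pi a}$. Thus $\phi'^+\le\phi^+$, and we conclude by symmetry.
\end{proof}

\subsection{Passing to the generic fibre}

Let $O$ be a complete discrete valuation ring with uniformizer $\varpi$ and algebraically closed residue field. Let $S$ be a complete noetherian local $O$-algebra with an augmentation $S\to O$. Let $\fX$ be a projective $S$-scheme, and let $\cA$ be a coherent sheaf of algebras on $\fX$, flat over $O$. Let $D_s$ and $D_{\bar\eta}$ be the bounded derived categories of coherent $\cA$-modules on the special and on the geometric generic fibre, supported on $\fX\otimes_SO$. A \emph{model} of an object of $D_{\bar\eta}$ is an extension of it to a bounded coherent complex with proper support over a finite extension of $O$. We write $i$ for the inclusion of the special fibre.

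The following lemma is proved by Langton's method of elementary modifications, which was adapted to complexes in \cite{AP}. Deformation results of this kind have been announced by Li, Macr\`i, Perry, Stellari and Zhao.

\begin{Lemma}\label{lift}
Let $\sigma=(Z,\cP)$ be a stability condition on $D_s$. The objects having a model $E$ with $i^*E\in\cP(\phi)$ are the semistable objects of phase $\phi$ of a stability condition on $D_{\bar\eta}$, with charge $Z(i^*E)$ and class $v(i^*E)$. It depends continuously on $\sigma$, and distances between slicings do not increase. An object with a stable reduction is stable.
\end{Lemma}

\begin{proof}
It suffices to work over $O$ and then take the union over finite extensions. We may also allow all generic fibres of complexes with support proper over $O$, since the category we want is a direct factor of this one. The class of $i^*E$ depends only on the generic fibre, as $i^*i_*$ vanishes on Grothendieck groups.

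For two models, $\Hom(E,E')$ is a finite $O$-module and $\Hom(E,E')/\varpi$ embeds in $\Hom(i^*E,i^*E')$. So $\Hom(E,E')=0$ if $\phi^-(i^*E)>\phi^+(i^*E')$. This gives the required vanishing of morphisms. Once filtrations are known to exist, it also shows that the phases of a generic fibre lie between the extremal phases of any reduction, which gives the claims on continuity and distances. If $i^*E$ is stable, a semistable reduction of a non-zero subobject of the same phase maps onto $i^*E$. Comparing masses, we get the last assertion.

It remains to construct Harder--Narasimhan filtrations. For a model $E$ let $A\to i^*E\to B$ be the triangle in which $A$ is the first Harder--Narasimhan factor. Choose $E$ so that $(m(i^*E),\phi(A),m(A))$ is lexicographically minimal. Let $E_1$ be the fibre of $E\to i_*B$. The triangle $B[1]\to i^*i_*B\to B$ yields a triangle
$$B\to i^*E_1\to A,$$
and $i^*E_1\to i^*E$ factors through $A$. Hence $m(i^*E_1)\le m(i^*E)$ and $\phi^+(i^*E_1)\le\phi(A)$. Both are equalities by minimality. The first factor $A_1$ of $i^*E_1$ then embeds in $A$, so $A_1\simeq A$, and $E_1$ is again minimal.

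Iterating, we get a tower $\dots\to E_2\to E_1\to E$. Its homotopy limit $E_\infty$, taken among quasi-coherent complexes, satisfies $i^*E_\infty\simeq A$. The complexes $R\Gamma(E_\infty(j))$ are derived $\varpi$-complete with finite dimensional reductions, so they are perfect over $O$. By Beilinson's resolution the direct image of $E_\infty$ under an affine morphism $\fX\to\PP^n_O$ is perfect. So $E_\infty$ is bounded and coherent, with proper support. The cone of $E_\infty\to E$ has reduction $B$, and we finish by induction on the mass.
\end{proof}

\subsection{Symplectic resolutions}\label{sympl}

We recall some facts from \cite{Na} and \cite{BPW}; a convenient summary is \cite[Section 2]{Lo2}. We have $N\simeq H^2(X,\ZZ)\simeq\ZZ^\rho$ and $b_1(X)=0$. Each $X_C$ has a universal graded Poisson deformation $\cX_C\to N_\CC$. The varieties $\cX_C$ are small projective resolutions of one affine cone $\cY$, and they are isomorphic to it over an open set $\cY^\circ$ whose complement has codimension $\geq3$. This identifies all the groups $\Pic\cX_C=\Pic X_C$ with $N$. Nef line bundles on $X_C$ are semiample, and $\cO_{X_C}$ and $\cO_{\cX_C}$ have no higher cohomology.

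\begin{Lemma}\label{weights}
Let $U$ be $X_C$ or $\cX_C$. Then $H^0(U,\Omega^1\otimes\Omega^1)$ and $H^1(U,\Omega^1)$ have non-negative weights, $H^0(U,\Omega^1)$ has positive weights, and $c_1$ identifies $N_\CC$ with the weight zero part of $H^1(U,\Omega^1)$.
\end{Lemma}

\begin{proof}
Consider the Bia{\l}ynicki-Birula cell of a fixed component $U_0$. Write $T_U|_{U_0}=T_{U_0}\oplus T'\oplus T''$, where $T'$ is tangent and $T''$ is normal to the cell. Both $T'^\vee$ and $T''$ have positive weights. The cohomology of a bundle $G$ with supports in the cell is computed from the groups
$$H^{*-\operatorname{rk}T''}\bigl(U_0,\ G|_{U_0}\otimes\Sym T'^\vee\otimes\Sym T''\otimes\det T''\bigr).$$
The open cell gives the claims about $H^0$, as its fixed component has $b_1=0$. For $G=\Omega^1$ all weights are non-negative. Weight zero in degree $1$ comes only from $H^1(U_0,\Omega^1_{U_0})$ for the open cell, and from $H^0(U_0,\cO)$ for the cells of codimension one. The total dimension is at most $b_2(U)=\rho$. Finally, $c_1$ is injective by restriction to complete curves.
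\end{proof}

Using the symplectic form and expanding along $X_C$, we get the following consequence.
\begin{equation}\label{fields}
\hbox{A vector field on $\cX_C$ tangent to the fibres over $N_\CC$ and of weight $\le-\ell$ is zero.}
\end{equation}

We need three facts about quantizations; see \cite[Sections 3, 5 and 6]{BPW}, \cite[Section 2.3]{Lo1} and \cite[Sections 2.2, 2.4 and 2.5]{Lo2}.

\begin{enumerate}
\item[(Q1)] $\cX_C$ has a canonical graded quantization $\cQ_C(0)$ over $\cO(N_\CC)[[\hbar]]$, with $\hbar$ of weight $\ell$. It has an $\cO(N_\CC)$-linear anti-involution $\tau$ with $\tau(\hbar)=-\hbar$, which is the identity modulo $\hbar$. Every $\lambda\in N$ quantizes to a graded bimodule $\cQ_C(\lambda)$ on which $ta-at=\hbar\langle t,\lambda\rangle a$ for $t\in N^\vee$.
\item[(Q2)] The algebra $\bA(0)$ and the bimodules $\bA(\lambda)$ of $\Gm$-finite global sections do not depend on $C$.
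\item[(Q3)] For $\mu\in N$ the bimodules $\bA(\pm\mu)$ give inverse Morita equivalences at generic parameters. That is, the image of $\bA(-\mu)\bA(\mu)$ in $\bA(0)/(\hbar-1)$ contains a non-zero polynomial $f_\mu\in\cO(N_\CC)$.
\end{enumerate}

In \cite{Lo2} the last fact is given for ample $\mu$, and the general case follows by taking products. We linearize the line bundles additively. By (\ref{fields}) and the absence of functions of negative weight, the bimodules in (Q1) are unique up to a unique isomorphism that is the identity modulo $\hbar$. So $\cQ_C=\bigoplus_\lambda\cQ_C(\lambda)$ is a sheaf of algebras, and $\tau$ extends to it. It quantizes the torsor $\widetilde\cX_C=\Spec_{\cX_C}\bigoplus_\lambda\cO(\lambda)$, which is symplectic by the relation in (Q1).

\subsection{Reduction modulo $p$}\label{reduction}

Choose finitely many vector bundles on $X$, including $T_X$ and a basis of $N$, that span $K_0(X)_\QQ$ modulo the kernel of the pairing with $D(X)$. Let $\Gamma=\bigoplus_{j\le 2d}\Gamma^j$ be the truncated polynomial ring over $\QQ$ on their formal Chern classes. For $\gamma\in\Gamma$ put $\langle E,\gamma\rangle=\int_X\ch(E)\gamma$. The space $\Gamma$ is spanned by the Chern characters of finitely many bundles $G$, and $\chi(E\otimes G)=\langle E,\ch (G)\td\rangle$, where $\td=\td X$. So $v(E)=\langle E,-\rangle$ lies in a fixed lattice. We do the same for every $X_C$. Let $\psi$ be the automorphism of $\Gamma$ that multiplies $\Gamma^j$ by $p^j$.

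We spread out all these data over a smooth finitely generated $\ZZ$-algebra $R\subset\CC$. This includes $\cQ_C$, $\tau$ and the finitely many $\bA(\mu)$ and $f_\mu$ used below. Indeed, they are obtained by microlocalization from finitely generated graded algebras and bimodules that are commutative modulo $\hbar$, so generic freeness applies. For each large prime $p$ we fix an algebraically closed field $k$ of characteristic $p$ and of the cardinality of $\CC$, and a homomorphism $R\to k$ with finite image. The statements of Subsection \ref{sympl} about coherent cohomology and quantizations remain true over $k$.

The homomorphism $R\to k$ lifts to an embedding $R\to W(k)$: it suffices to lift \'etale coordinates to algebraically independent elements. The algebraic closure of $W(k)[1/p]$ is isomorphic to $\CC$ over $R$. So Lemma \ref{lift} transfers stability conditions from $D(X_k)$ to $D(X_\CC)$, preserving the charges $Z_z$. The support property for $v$ becomes the full support property. We call this \emph{lifting to $\CC$}.

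From now on we work over $k$. \emph{Constants denoted by $c$ do not depend on $p$.}

\section{Stability conditions of large volume}

\subsection{Products of elliptic curves}

Let $A$ be the $n$-th power of an elliptic curve, and let $H_j$ be the pullback of the origin from the $j$-th factor. For $w\in\HH^n$ put $Z^A_w(E)=-\int_Ae^{-\sum w_jH_j}\ch (E)$. We use the lattice formed by the coefficients of this polynomial. The following results are due to Y.~Liu \cite{Liu}, Fu--Li--Zhao, the authors of \cite{LMPSZ} and C.~Li \cite{Li}. For an arbitrary field see \cite[Sections 3--5]{LLL}, in particular Theorems 4.1 and 4.2.

\begin{enumerate}
\item[(E1)] For every stability condition on $A$ the skyscraper sheaves are stable of a common phase. This phase and the charge determine the stability condition. There is one with charge $Z^A_{(i,\dots,i)}$.
\item[(E2)] Every stability condition on $A$ satisfies $\phi^+(E(-H_j))\le\phi^+(E)$.
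\item[(E3)] For an isogeny of degree prime to $p$, the objects with semistable direct image define a stability condition. So do the objects with semistable inverse image.
\item[(E4)] Let $q:A\to\PP^n$ be the quotient by $\{\pm1\}^n\rtimes S_n$. The kernel of the functor $q^*q_*$ is filtered by graphs of group elements, twisted by line bundles $\cO(-\sum a_jH_j)$ with $a_j\ge0$. Consequently, for an invariant stability condition the objects $E$ with $q^*E$ semistable define a stability condition on $\PP^n$.
\end{enumerate}

Taking products of the filtrations, we see that (E4) also applies to a product of such quotient maps; compare \cite{Ch}. We need estimates that do not depend on the characteristic. For a related distance estimate over $\CC$ see \cite{CF}.

\begin{Lemma}\label{elliptic}
There is a continuous family $\sigma^A_w$, $w\in\HH^n$, with charges $Z^A_w$ and points of phase $1$. It has the following properties.
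\begin{enumerate}
\item $|\partial Z^A_w(E)/\partial w_j|\le2|Z^A_w(E)|/\Im w_j$ for semistable $E$.
\item If $a\in\ZZ^n$, $\Im w_j\ge1$ and $|a_j+w_j|\le b\Im w_j$ for all $j$, then $h^*(E(a))\le c(n,b)\,m_w(E)$ for all $E$.
\item $\cO(a)$ is stable of phase $1+\frac1\pi\sum_j\arg(a_j-w_j)$, with arguments in $(-\pi,0)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The family exists near $(i,\dots,i)$ by deformation. Twisting by $H_j$, and (E3) for multiplication by $e$ on the $j$-th factor, act by $w_j\mapsto w_j+1$ and $w_j\mapsto e^{\pm2}w_j$. For $e$ prime to $p$ these maps generate a dense subgroup of the affine group of $\HH$. So the family exists everywhere, and it is continuous by (E1). Again by (E1), the Fourier--Mukai transform in the $j$-th factor acts by $w_j\mapsto-1/w_j$, up to a rotation and rescaling that divides the charge by $\pm w_j$.

(1) By (E2), replacing $w_j$ by $w_j+1$ does not increase $\phi^+$. By (E3) the same holds for $w_j+e^{-2}$. So the logarithmic derivative $u=\partial_j\log Z^A_w(E)$ satisfies $\Im u\le0$. Apply this after a translation and a Fourier--Mukai transform. With $y=\Im w_j$ we get $\Im((x+iy)^2u)\le y$ for a dense set of real $x$, hence for all of them. The values $x=0$ and $x=\pm y$ give $-1/y\le\Im u\le0$ and $|\Re u|\le1/(2y)$.

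(2) First let $w=(i,\dots,i)$. The object $E\otimes\cO_0$ is an iterated cone of the $2^n$ objects $E(-\sum_{j\in J}H_j)$. So by (1) its mass is at most $c\,m_w(E)$. This mass is the total dimension of the fibre of $E$ at $0$. Applying this to the Fourier--Mukai transform of $E$, which has the same mass as $E$, we get $h^*(E)\le c\,m_w(E)$. Direct images under isogenies preserve $h^*$, so the same bound holds at $w=(ie_1^2,\dots,ie_n^2)$ with $e_j$ prime to $p$. Twisting and (1) give the general case.

(3) The sheaf $\cO_A$ is the Fourier--Mukai transform of a point, so all $\cO(a)$ are stable. By continuity the formula holds up to an even integer independent of $w$. The non-zero maps $\cO(a)\to\cO_0\to\cO(a)[n]$ show that the phase lies in $[1-n,1]$ for all $w$. So this integer is zero.
\end{proof}

\subsection{Correcting the charge}

Let $C$ be the ample cone of $X$. Choose globally generated line bundles $L_1,\dots,L_r$ that generate the group $N$ and the cone $\overline C$, with $L_1$ very ample. Put $L_C=\sum L_j$, and put $z(w)=\sum w_jL_j$ for $w\in\HH^r$. We write $\partial_j$ for the derivative in the direction $L_j$.

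The $L_j$ define an affine morphism $g:X\to P=\prod\PP^{n_j}$. Let $q:A\to P$ be the product of the maps in (E4). Take the stability condition of Lemma \ref{elliptic} whose parameters in the $j$-th block are all equal to $2w_j$. It is invariant by (E1), so it descends to $P$. We normalize its charge to be $-\int_Pe^{-w}\ch$. Since $\deg q$ is prime to $p$, the cohomology of an object on $P$ is a direct summand of the cohomology of its pullback to $A$.

Embed $X$ in the product of $P$ with an affine space. There $\cO_X$ is a direct summand of a fixed finite complex $\dots\to G_2\to G_1\to\cO$, whose terms are sums of line bundles from $P$. If all $\Im w_j$ exceed some constant, these line bundles move phases by less than $1$, by Lemma \ref{elliptic}(1). So Lemma \ref{induce} gives stability conditions $\sigma^0_w$ on $D(X)$ with charges
$$Z^0_w(E)=-\langle E,\ e^{-z(w)}\td X/g^*\td P\rangle .$$
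The skyscraper sheaves are semistable of phase $1$ for them. To correct the charge we use the Frobenius morphism; see \cite{LLPZ} for another use of it in this context.

\begin{Proposition}\label{large}
Fix $0<\delta\le1$. For large $p$ there is a continuous $N$-equivariant family $\sigma_z$ with charges $Z_z$, defined for $z=z(w)$ with all $\Im w_j\ge\delta p$, for which the skyscraper sheaves are stable of phase $1$. It has the following properties.
\begin{enumerate}
\item $|\langle E,e^{-z}\gamma\rangle|\le c(\delta,\gamma)\,p^{-e}\,m_z(E)$ for $\gamma\in\Gamma^e$.
\item $|\partial_jZ_z(E)|\le c(\delta)\,m_z(E)/\Im w_j$.
\item For $\eta>0$ there is $\epsilon_0>0$, independent of $\delta$, such that for large $p$ and every integer $a$ with all $|w_j|\le\epsilon_0a$ we have
$$H^{\le0}(E\otimes L_C^{-a})=0\ \hbox{ if }\phi^+(E)<1-\eta,\qquad H^{>0}(E\otimes L_C^{a})=0\ \hbox{ if }\phi^-(E)>\eta .$$
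\end{enumerate}
\end{Proposition}

\begin{proof}
We first prove (1) for the mass $m^0_w$ of $\sigma^0_w$. Let $G$ be one of the bundles whose Chern characters span $\Gamma$. Over $R$ it is a direct summand of an iterated extension of finitely many shifts of powers $L_1^b$. So $\Fr^*G$ has the same description in terms of $L_1^{pb}$. By Lemma \ref{elliptic}(2), for $a\in\ZZ^r$ with $|a_j+\Re w_j|\le\Im w_j$ we have
$$\bigl|\langle E,\ e^{z(a)}\td\cdot\,\psi(\ch G)\rangle\bigr|\le h^*\Bigl(E\otimes\bigotimes L_j^{a_j}\otimes\Fr^*G\Bigr)\le c(\delta)\,m^0_w(E).$$
The expression inside the absolute value is a polynomial in $a$ of degree $\le2d$. By Lagrange interpolation a bound of the same form holds at $a=-w$. Thus $|\langle E,e^{-z}\td\cdot\,\gamma\rangle|\le c\,p^{-e}m_w^0(E)$ for $\gamma\in\Gamma^e$. Since $\gamma/\td$ has only components of degree $\ge e$, this gives (1) for $m_w^0$.

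In particular, $\sigma^0_w$ has the support property for $v$, and $|Z_z-Z^0_w|\le(c/p)\,m^0_w$. So $\sigma_w^0$ deforms to a stability condition $\sigma_z$ with charge $Z_z$, at distance $\le c/p$. The fibres of $w\mapsto z(w)$ are convex, so it depends only on $z$. Equivariance and (1) follow. For (2) apply Cauchy's inequality on the disc of radius $\frac12\Im w_j$. On this disc $|Z(E)|\le c\,m^0_w(E)$, by (1) for $\delta/2$ and Lemma \ref{elliptic}(1).

The mass of $\cO_x$ is less than $2$. Let $E$ be one of its stable factors. By (1), discreteness of $v$ and descending induction on $e$, we get $\langle E,\Gamma^e\rangle=0$ for $e>0$. So $Z_z(E)=-\chi(E)$ is a non-zero integer. Hence there is only one factor, and $\cO_x$ is stable of phase $1$.

If $\epsilon_0$ is small, Lemma \ref{elliptic}(3) shows that the phases of $q^*\cO(a,\dots,a)$ and of $q^*\cO(-a,\dots,-a)[\dim A]$ are within $\eta/2$ of $1$. Now (3) follows by comparing them with the phases of $q^*g_*E$, using Serre duality on $A$ for the second assertion.
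\end{proof}

\section{Quantization in positive characteristic}

In this section we drop $C$ from the notation when possible. The results are variants of those of \cite{BK} and \cite{Ka}; for quiver varieties see also \cite{BL}. We give direct proofs, since we need them for the reduction of $\cQ$ and we need the Chern character of the splitting bundle.

\subsection{The centre}

\begin{Proposition}\label{centre}
For large $p$ the inclusion $\cO_{\widetilde\cX}^{\,p}\subset\cO_{\widetilde\cX}$ lifts to an algebra homomorphism $s$ into the centre of $\cQ$, compatible with $\tau$, $\Gm$ and the $N$-grading. For $t\in N^\vee$ we have $s(t^p)=t^p-\hbar^{p-1}t$. The induced map $\cO(\cY)^p\to\bA(0)$ does not depend on $C$.
\end{Proposition}

\begin{proof}
Write $\cO=\cO_{\widetilde\cX}$ and $\cO'=\cO^p$. All maps below preserve the $N$-grading. We construct by induction equivariant homomorphisms $s_n:\cO'\to\cQ/\hbar^n$ whose values lift to central elements of $\cQ/\hbar^{n+1}$. For $n=1$ we take the inclusion.

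Since $\cO'$ is smooth, $s_n$ lifts locally to a homomorphism $\tilde s$ into the centre of $\cQ/\hbar^{n+1}$. For $f\in\cO'$ the derivation $\hbar^{-n-1}[\tilde s(f),-]$ reduces to a symplectic vector field, i.e., to a closed $1$-form $\xi(f)$. The map $\xi$ is a derivation. Replacing $\tilde s$ by $\tilde s+\hbar^n\beta$, where $\beta:\cO'\to\cO$ is a derivation, adds $d\beta$ to $\xi$. By the Cartier isomorphism, closed forms modulo exact forms are identified with $\Omega^1_{\cO'}$. So we get a class
$$o_1\in H^0(T_{\cO'}\otimes\Omega^1_{\cO'}).$$
If it vanishes, the local lifts with $\xi=0$ form a torsor, with a class $o_2\in H^1(T_{\cO'})$.

Both classes have weight $-n\ell$, and applying $\tau$ shows that $o_j=(-1)^no_j$. The bundle of invariant $1$-forms on $\widetilde\cX$ is an extension of $\cO_\cX^\rho$ by $\Omega^1_\cX$. So Lemma \ref{weights} and the symplectic form show that the weights of the above two groups, in $N$-degree zero, are multiples of $p$ and are at least $-p\ell$. If $p\nmid2\ell$, a non-zero class would require $n$ to be even, divisible by $p$ and at most $p$. So both classes vanish. The global lifts with $\xi=0$ form an affine space, in which the linearly reductive group $\Gm\times\langle\tau\rangle$ has a fixed point. This is $s_{n+1}$.

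By (Q1) the element $t^p-\hbar^{p-1}t$ is central. Suppose that its difference with $s(t^p)$ has leading term $\hbar^nf\neq0$. Then $f$ is a global $p$-th power of weight $(p-n)\ell$. So $n=p$, which contradicts $\tau$-invariance.

Finally, for two chambers the maps $s_C,s_{C'}:\cO(\cY)^p\to\bA(0)$ take values that commute with the bimodules $\bA(\lambda)$. So the leading term of their difference is a derivation with values in $\cO(\cY)^p$. It kills all $t^p$ and has weight $-n\ell$ for a positive multiple $n$ of $p$. Since $\cX\to\cY$ is small, it is the Frobenius twist of a vector field as in (\ref{fields}). So it vanishes.
\end{proof}

\subsection{Splitting bundles}

Let $\widehat X$ and $\widehat\cX$ be the base changes of $X$ and $\cX$ to the completed local rings at the vertices of $Y$ and $\cY$. The method of the next lemma is that of Kubrak and Travkin \cite{KT}.

\begin{Lemma}\label{brauer}
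For large $p$ the Brauer groups of $\widehat X$ and $\widehat\cX$ have no $p$-torsion.
\end{Lemma}

\begin{proof}
The $p$-torsion is the cokernel of $\Pic/p\to H^1_{\acute et}(\cO^*/\cO^{*p})$. We use the exact sequence
$$0\to\cO^*/\cO^{*p}\to\Omega^1_{\rm cl}\xrightarrow{\ \mathsf C-\iota\ }\Omega^1\to0,$$
where $\mathsf C$ is the Cartier operator and $\iota$ is the inclusion. As $H^{>0}(\cO)=0$, the operator $\mathsf C$ is onto on $H^0$ and bijective on $H^1$. The cohomology groups of the last two sheaves are the products of the weight spaces of the corresponding groups on $X$ or $\cX$. The map $\iota$ preserves weights, while $\mathsf C$ divides them by $p$.

All weights in $H^0(\Omega^1)$ are positive, so a geometric series shows that $\mathsf C-\iota$ is onto on $H^0$. Therefore $H^1(\cO^*/\cO^{*p})$ is the fixed space of the $p$-linear operator $\iota\mathsf C^{-1}$ on $H^1(\Omega^1)$. It lies in weight zero. By Lemma \ref{weights} it has dimension at most $\rho$ over ${\mathbb F}_p$, and it contains $N/pN$.
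\end{proof}

Put $\cA=\cQ(0)/(N^\vee)$ and $\cL_\lambda=\cQ(\lambda)/\cQ(\lambda)N^\vee$. Then $\cA$ is a quantization of $X$, and the right $\cA$-module $\cL_\lambda$ quantizes $\lambda$. Its endomorphism algebra is $\cA_\lambda=\cQ(0)/(t-\hbar\langle t,\lambda\rangle)$. By means of $s$ these become locally free sheaves on the formal Frobenius twist $X^{(1)}[[\hbar]]$, and $\cQ(0)$ becomes one on $\cX^{(1)}[[\hbar]]$. After completing at the vertex they algebraize, by Grothendieck's existence theorem. So we are in the situation of Lemma \ref{lift} with $O=k[[\hbar]]$ and $D_s=D(X)$.

Let $K$ be the algebraic closure of $k((\hbar))$. The fields $K$ and $k$ have the same cardinality, and $R\to k$ has finite image. So there is an isomorphism $K\simeq k$ that identifies $X^{(1)}\otimes_kK$ with $X$, and likewise for everything defined over $R$. We fix it. After extending scalars to $K$, the above sheaves become bundles on $\widehat X$ and $\widehat\cX$. By Hensel's lemma applied to $t^p-\hbar^{p-1}t$, the algebra $\cQ(0)$ on $\widehat\cX$ is a product of algebras $\cQ^\lambda$, $\lambda\in N/pN$, and $\cQ^\lambda$ restricts to $\cA_\lambda$ on $\widehat X$.

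\begin{Proposition}\label{split}
There are vector bundles $\cV_\lambda$ on $\widehat\cX$ and $V$ on $\widehat X$, of rank $p^d$, such that $\cQ^\lambda=\cEnd\,\cV_\lambda$ and $\cA=\cEnd\,V$, the bundle $\cV_\lambda$ restricts to $V_\lambda=\cL_\lambda\otimes_\cA V$, and
$$\ch V=p^d\,\psi^{-1}(\sqrt{\td})/\sqrt{\td}$$
modulo numerical equivalence on $F$.
\end{Proposition}

\begin{proof}
A $K$-point of $F$ extends over the ring of integers $O'$ of a finite extension of $k((\hbar))$. The fibre of $\cA_\lambda$ there is a free $O'$-algebra whose reduction is $k[x_1,\dots,x_{2d}]/(x_j^p)$. A saturated two-sided ideal is preserved by the derivations $\hbar^{-1}[a,-]$. So its reduction is preserved by Hamiltonian vector fields, hence by all vector fields. It is therefore zero or the unit ideal. Thus the fibre over $K$ is simple, and $\cQ^\lambda$ is an Azumaya algebra of degree $p^d$. It splits by Lemma \ref{brauer}. Splitting bundles are unique up to line bundles, and line bundles extend from $\widehat X$ to $\widehat\cX$ since $H^2(\cO)=0$. So it remains to normalize $V$.

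Numerical classes on $F$ do not change under extension of algebraically closed fields, so $\operatorname{Aut}(K/k)$ acts trivially on them. The anti-involution $\tau$ shows that $V^\vee$ is a conjugate of $V$, by an automorphism with $\hbar\mapsto-\hbar$, tensored by a line bundle $\cN$. So $\ch V^\vee=\ch V\cdot\ch\cN$. In particular $c_1(V)/p^d$ is the class of the line bundle $\det V\otimes\cN^{(p^d-1)/2}$. After twisting $V$ we may assume that $c_1(V)=0$, and then $\ch V^\vee=\ch V$. As $\cA$ is a flat deformation of $\Fr_*\cO_X$, we get
$$(\ch V)^2=\ch\Fr_*\cO_X=p^{2d}\,\psi^{-1}(\td)/\td .\qedhere$$
\end{proof}

The functor $E\mapsto V\otimes E$ identifies $D(X)$ with the category $D_{\bar\eta}$ of Lemma \ref{lift}. Let $M\in D(X)$ be the reduction of a model of $V\otimes E$. For a bundle $G$ defined over $R$ we have $\chi(M\otimes\Fr^*G)=\chi(V\otimes E\otimes G)$. By Proposition \ref{split} and linearity, with $\ch G$ replaced by $\gamma/\psi^{-1}(\sqrt{\td})$, this gives
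\begin{equation}\label{scaling}
\langle M,\ \sqrt{\td}\cdot\psi(\gamma)\rangle=p^d\,\langle E,\ \sqrt{\td}\cdot\gamma\rangle,\qquad\gamma\in\Gamma .
\end{equation}
Moreover, $R\Gamma(V_\lambda\otimes E)$ is the generic fibre of a perfect complex with reduction $R\Gamma(M\otimes\lambda)$. In particular
\begin{equation}\label{euler}
\chi(V_\lambda\otimes E)=p^d\,\langle E,\ e^{\lambda/p}\sqrt{\td}\cdot\psi^{-1}(\sqrt{\td})\rangle .
\end{equation}

Since $H^{>0}(\cO)=0$, the bundles $V_\lambda$ and $\cV_\lambda$ have no higher self-extensions. For the same reason quantizations of line bundles are unique, so $V_{\lambda+p\mu}\simeq V_\lambda\otimes\mu$. The algebras $\End\cV_\lambda$ and $\Lambda_\lambda=\End V_\lambda$ are obtained from $\bA(0)$ by extension of scalars, completion along the centre and passage to quotients. By (Q2) and Proposition \ref{centre} they do not depend on $C$.

\begin{Lemma}\label{witt}
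The bundles $V_{\lambda,C}$ lift to $W(k)$, together with the isomorphisms between their endomorphism algebras over the completed local ring of $Y$.
\end{Lemma}

\begin{proof}
The bundles $\cV_{\lambda,C}$ lift because their higher self-extensions vanish. By Grothendieck duality the module $\End\cV_\lambda$ is maximal Cohen--Macaulay over the completion of $\cY$. Let $U$ be the preimage of $\cY^\circ$ in this completion. The complement of $U$ has codimension $\ge3$, so $H^0(U,\cEnd\,\cV_\lambda)=\End\cV_\lambda$ and $H^1(U,\cEnd\,\cV_\lambda)=0$.

Over $U$ the isomorphism of algebras comes from an isomorphism $\cV_{\lambda,C'}\simeq\cV_{\lambda,C}\otimes\cN$. The line bundle $\cN$ extends to $\widehat\cX_C$ and lifts to $W(k)$. By the vanishing of $H^1$ the isomorphism lifts compatibly to all $W_n(k)$. We take endomorphisms over $U$, pass to the limit and restrict to $\widehat X_C$.
\end{proof}

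\section{Proof of Theorem \ref{main}}

For a stability condition $\sigma$ on $D(X)$, let $\mathsf R\sigma$ be the stability condition on $D_{\bar\eta}=D(X)$ given by Lemma \ref{lift}, with its charge divided by $p^d$. By (\ref{scaling}), if $\sigma$ has charge $Z_{pz}$ then $\mathsf R\sigma$ has charge $Z_z$. Also $\mathsf R$ preserves the support property for $v$, and $\mathsf R(\sigma\otimes L^p)=\mathsf R\sigma\otimes L$. The object $V\otimes\cO_x$ has a model whose reduction is a sheaf of finite length. So if the skyscraper sheaves are semistable of phase $1$ for $\sigma$, the same holds for $\mathsf R\sigma$.

Let $T=\{z(w):\Im w_j>p\hbox{ for all }j\}$. On this convex set we have the families $\sigma_z$ and $\mathsf R\sigma_{pz}$, with the same charges. If all $\Im w_j$ are large, both satisfy the assumptions of Lemma \ref{unique} for $L=L_1^2$, by Proposition \ref{large}(2). Hence
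\begin{equation}\label{fixed}
\sigma_z=\mathsf R\sigma_{pz}
\end{equation}
on $T$. The right hand side is defined on $p^{-1}T\supset T$. Iterating, we extend the family to
$$\bigcup_{e\geq0} p^{-e}T=T_C:=N_\RR+iC,$$
so that (\ref{fixed}) holds everywhere. The extension is continuous and $N$-equivariant. A semistable object has a semistable reduction, and Proposition \ref{large}(2) is invariant under scaling. So
\begin{equation}\label{lipschitz}
|\partial_jZ_{z(w)}(E)|\le c\,|Z_{z(w)}(E)|/\Im w_j
\end{equation}
for all $w\in\HH^r$ and all $\sigma_{z(w)}$-semistable $E$. Multiplying by $\Im w_j$ and summing over $j$, we get the inequality of the theorem.

The sheaf $\cO_x$ is semistable of phase $1$ on $T_C$, and the locus where it is not stable is closed. At a point of this locus let $E\subsetneq\cO_x$ be a stable subobject of phase $1$. Nearby $E$ remains stable, so its phase is at most $1$. By the open mapping theorem $Z_z(E)$ is constant. So the locus is also open. It misses $T$, so it is empty.

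Lifting the family to $\CC$ as in Subsection \ref{reduction} finishes the proof. \qed

\medskip

We record one more consequence of (\ref{scaling}), (\ref{fixed}) and Proposition \ref{large}(1):
\begin{equation}\label{uniform}
\hbox{on a compact subset of $T_C$, the function $\kappa(\sigma_z)$ is bounded uniformly for large $p$.}
\end{equation}

\section{Hearts of finite length}

We write $\sigma^C_z$ for the family constructed above on $X_C$ over $k$. For $\lambda,\mu\in N$ we write $\lambda\sim\lambda+\mu$ if $f_\mu(\lambda)f_{-\mu}(\lambda+\mu)\neq0$ in $k$. By (Q3) each of the bundles $V_\lambda$ and $V_{\lambda+\mu}$ is then a direct summand of a sum of copies of the other. We say that $\lambda$ is \emph{$(C,\epsilon)$-good} if
$$\lambda+aL_C\sim\lambda+(a+1)L_C\qquad\hbox{for all integers }|a|\le\epsilon p.$$
Since $V_{\lambda+p\mu}\simeq V_\lambda\otimes\mu$, we may keep $\lambda/p$ in a fixed bounded set, and we do so in this section.

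\begin{Proposition}\label{heart}
Fix $\epsilon>0$. Let $p$ be large and let $\lambda$ be $(C,\epsilon)$-good.
\begin{enumerate}
\item $V_\lambda$ is a tilting generator. So $\Phi_{\lambda,C}=R\Gamma(V_\lambda\otimes-)$ identifies $D(X_C)$ with the category of bounded complexes of $\Lambda_\lambda$-modules with cohomology of finite length. Let $\cB_\lambda$ be the corresponding heart.
\item The classes $v(S)$ of the simple objects of $\cB_\lambda$ belong to a finite set independent of $p$ and $\lambda$.
\item On some ball centred at $-\lambda/p$ we have $\Re Z_z(S)<0$ for all simple $S$. On the intersection of this ball with $T_C$, the heart $\cP(\frac12,\frac32]$ of $\sigma^C_z$ is $\cB_\lambda$.
\end{enumerate}
\end{Proposition}

\begin{proof}
(1) Put $L=L_C$. Over $R$ choose the first $2d+2$ terms of a left resolution of $\cO_X$ by sums of negative powers of $L$. Choose each power $L^{-a}$ so that the preceding kernel, tensored by $L^a$, has no $H^1$. After twisting by any $\nu\in N$, this resolution lifts step by step to a resolution of $\cL_\nu$. So $V_\nu$ lies in the thick subcategory generated by $V_{\nu-aL}$, $1\le a\le c$. If $\epsilon p>c$, it follows that the thick subcategory generated by $V_\lambda$ contains all $V_{\lambda-aL}$, $a\ge0$. These include the bundles $V_\lambda\otimes L^{-b}$, $b\geq0$, which generate.

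(3) Let $U_0=\{z(w):|w_j-i|<\frac12\hbox{ for all }j\}$, and let $U_1\supset U_0$ be a ball centred at $0$. There is $0<\eta<\frac14$ such that every non-zero polynomial $f$ of degree $\le2d$ with $|\arg f|\le\pi\eta$ on $U_0$ has positive real part on $U_1$. Indeed, as $\eta\to0$, a limit of normalized polynomials of this kind is real and non-negative on $U_0$, so it is a positive constant.

Take $\epsilon_0$ from Proposition \ref{large}(3), and put $\epsilon'=\epsilon_0\epsilon/4$ and $a=\lfloor\epsilon p\rfloor$. Let $z\in-\lambda/p+\epsilon'U_0$, and let $E$ be $\sigma^C_z$-semistable of phase $\phi$. By (\ref{fixed}), $V\otimes E$ has a reduction $M$ such that $M\otimes\lambda$ is semistable of phase $\phi$ at the point $pz+\lambda\in p\epsilon'U_0$. Proposition \ref{large}(3) and semicontinuity give
$$H^{\le0}(V_{\lambda-aL}\otimes E)=0\ \hbox{ if }\phi<1-\eta,\qquad H^{>0}(V_{\lambda+aL}\otimes E)=0\ \hbox{ if }\phi>\eta .$$
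As $\lambda$ is $(C,\epsilon)$-good, we can replace both bundles by $V_\lambda$. Hence there are no semistable objects with phase in $(\eta,1-\eta)$, and $\cB_\lambda=\cP[1-\eta,1+\eta]$. By the choice of $\eta$, the polynomials $-Z_z(S)$ have positive real part on the ball $-\lambda/p+\epsilon'U_1$. So $\cB_\lambda$ and $Z_z$ define a family of stability conditions on this ball. It agrees with $\sigma^C_z$ on the intersection with $T_C$, which is convex.

(2) The indecomposable projective $\Lambda_\lambda$-modules correspond to non-zero vector bundles. So every simple $S$ is a composition factor of $\cO_x\in\cB_\lambda$. At $z=-\lambda/p+i\epsilon'L$ we therefore have $m_z(S)\le1/\cos\pi\eta$. Now apply (\ref{uniform}).
\end{proof}

Fix a finite set $\Xi\subset N$ on which no non-zero polynomial of degree $\le2d$ vanishes. We say that $\lambda$ is \emph{$\epsilon$-good} if it is $(C,\epsilon)$-good for all $C$ and $\lambda\sim\lambda+\mu$ for all $\mu\in\Xi$. A non-zero polynomial of bounded degree has at most $cp^{\rho-1}$ zeros in $N/pN$. So the proportion of classes in $N/pN$ that are not $\epsilon$-good is at most $c\epsilon+c/p$. Thus, given a non-empty open subset of $N_\RR$, there is $\epsilon>0$ such that for all large $p$ it contains a point $-\lambda/p$ with $\epsilon$-good $\lambda$.

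In particular $K_0(D(X_C))$ is free of finite rank. The family $\sigma^C_z$ has the support property with respect to this whole group at some point, hence everywhere.

\begin{Proposition}\label{compare}
For large $p$ and $\epsilon$-good $\lambda$, the charge $Z_z\circ\Phi_{\lambda,C}^{-1}$ does not depend on $C$.
\end{Proposition}

\begin{proof}
Let $S$ be a simple $\Lambda_\lambda$-module and put $S_C=\Phi_{\lambda,C}^{-1}(S)$. For $\mu\in\Xi$ the natural map
$$\bA(\mu)\otimes_{\bA(0)}S\to H^0(V_{\lambda+\mu}\otimes S_C)$$
is an isomorphism (the tensor product here is not derived). Indeed, by (Q3) there are $a_j\in\bA(\mu)$ and $b_j\in\bA(-\mu)$ such that $\sum a_jb_j$ acts on both sides by a non-zero scalar. Up to this scalar the inverse is $y\mapsto\sum a_j\otimes b_jy$. The other cohomology groups vanish. So by (Q2) the number $\chi(V_{\lambda+\mu}\otimes S_C)$ does not depend on $C$.

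By (\ref{euler}) the polynomial $\langle S_C,e^{-z}\sqrt{\td}\cdot\psi^{-1}(\sqrt{\td})\rangle$ does not depend on $C$ either. By Proposition \ref{heart}(2) its coefficients differ from those of $-Z_z(S_C)$ by at most $c/p$. But the polynomials $Z_z(S_C)$ belong to a finite set independent of $p$. So for large $p$ they are equal.
\end{proof}

\section{Proof of Theorem \ref{main2}}

\subsection{The hyperplane arrangement}

We call $z\in N_\RR+i\overline C$ \emph{$C$-regular} if the family $\sigma^C$ extends, with charges $Z$, to a neighbourhood of $z$ in $N_\CC$. By the deformation theorem and convexity of $T_C$, this holds as soon as $\kappa$ is bounded along one sequence in $T_C$ tending to $z$. Regular points are preserved by translations by $N$ and, by (\ref{fixed}), by the map $z\mapsto z/p$. Faces of $\overline C$ are taken relatively open.

\begin{Lemma}\label{faces}
Let $\Theta$ be a face of $\overline C$ and let $B\in N_\RR$. If $B$, or some point of $B+i\Theta$, is $C$-regular, then all points of $B+\operatorname{span}\Theta+i\Theta$ are $C$-regular.
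\end{Lemma}

\begin{proof}
Regularity is an open condition, so the first case reduces to the second. The points in question are $B+\sum w_jL_j$, where $L_j$ runs over the generators in $\overline\Theta$ and $w_j\in\HH$. Join two of them by a segment in the variables $w_j$, and translate it by $i\eta L_C$, $\eta>0$. By (\ref{lipschitz}) the stability conditions at its ends stay at bounded distance as $\eta\to0$. So if $\kappa$ stays bounded at one end, it stays bounded at the other.
\end{proof}

Let $\Theta\subset\alpha^\perp$ be a facet of $\overline C$, with $\alpha\in N^\vee$ primitive. We call $b\in\RR$ \emph{singular} for $(C,\Theta)$ if the points $z$ with $\Im z\in\Theta$ and $\alpha(z)=b$ are not $C$-regular. By Lemma \ref{faces} it suffices to check this at one such point. The set of singular values is preserved by integer translations and by multiplication by $p$.

\begin{Lemma}\label{finite}
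There is a finite subset of $\RR/\ZZ$ that contains all singular values for infinitely many primes $p$.
\end{Lemma}

\begin{proof}
We treat the chambers one at a time. Put $L=L_C$, and choose $\lambda_0$ so that $f_L(\lambda_0+aL)f_{-L}(\lambda_0+(a+1)L)$ is a non-zero polynomial in $a$. It has a bounded number of roots $a\in\ZZ/p$. After passing to a subsequence of primes, the corresponding points $a/p$ converge to a finite subset of $\RR/\ZZ$, to which we add $0$. Let $J\subset(0,1)$ be one of the complementary intervals.

For a compact interval $J'\subset J$ there is $\epsilon>0$ such that, for large $p$, all $\lambda_0+aL$ with $a/p\in J'$ are $(C,\epsilon)$-good and give the same heart $\cB$. Apply Proposition \ref{heart}(2) near the midpoint of $J$. After passing to a subsequence, the set of polynomials $Z_z(S)$, with $S$ simple in $\cB$, does not depend on $p$. The radius of the ball in the proof of Proposition \ref{heart}(3) depends only on $\epsilon$. So these polynomials are negative on $-J'L$ for every $J'$, hence on all of $-JL$.

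Thus, for every large prime in the subsequence, $\cB$ and $Z_z$ define stability conditions near the whole segment $-JL$. They agree with $\sigma^C$ on $T_C$ near the midpoint, hence along the whole segment. So the segment consists of $C$-regular points. As $\alpha(L)\neq0$, Lemma \ref{faces} finishes the proof.
\end{proof}

The finite set in Lemma \ref{finite} defines a periodic arrangement in $N_\RR$, independent of $p$, whose complement has finitely many components modulo $N$. We now fix one prime $p$ as in the lemma, so large that each of these components contains a point $-\lambda/p$ to which Propositions \ref{heart} and \ref{compare} apply. Translates by $N$ are treated by tensoring with line bundles.

Let $\cH$ be the set of hyperplanes $\{\alpha(z)=b\}$ with $b$ singular for some $(C,\Theta)$, $\Theta\subset\alpha^\perp$. For each $(C,\Theta)$ the singular values form a finite subset of $\RR/\ZZ$ that is preserved by multiplication by $p$. So they are rational.

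\subsection{Alcoves}

An \emph{alcove} is a component of the complement of $\cH$ in $N_\RR$. In each alcove $\fa$ we choose a point $-\lambda/p$ as above. We write $\Phi_{\fa,C}:D(X_C)\to D_\fa$ for the corresponding equivalences, and we use them to transport all the families $\sigma^C$ to $D_\fa$. For a simple module $S$ put $q_S(z)=-Z_z(S)$. This is a polynomial with real coefficients. Where all $\Re q_S$ are positive, the heart $\cB_\lambda$ and $Z_z$ define a stability condition $\sigma^\fa_z$, for which all $S$ are stable.

\begin{Proposition}\label{alcove}
All $q_S$ are positive on $\fa$. For every $C$ we have $\sigma^C=\sigma^\fa$ on $T_C$ near each point of $\fa$.
\end{Proposition}

\begin{proof}
Let $\Pi$ be the component of $\{B\in N_\RR:q_S(B)>0\hbox{ for all }S\}$ that contains $-\lambda/p$. By connectedness the second assertion holds near each point of $\Pi$. We have to show that the semialgebraic set $\partial\Pi\cap\fa$ is empty.

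Suppose first that it has dimension $\rho-1$, and let $B$ be a general point of a piece of this dimension. Near $B$ we can write $q_S=h^{n_S}u_S$, where $h$ is a real polynomial with $h(B)=0$ and $dh\neq0$, the side $h>0$ lies in $\Pi$, and $u_S(B)>0$. Some $n_S$ is positive. There are two cases.
\begin{itemize}
\item The hyperplane $\ker dh(B)$ is not a wall. Then it contains a vector $\theta$ of an open chamber $C$.
\item The tangent hyperplanes of $\{h=0\}$ near $B$ are all equal to a wall $\alpha^\perp$. Then we can take $h=\pm(\alpha-b)$. Since $B\in\fa$, the value $b$ is not singular. We choose $\theta$ in a facet $\Theta\subset\alpha^\perp$ of a chamber $C$.
\end{itemize}
Complete $h$ by real linear functions $y$ to a system of local holomorphic coordinates. Let $z_\delta(t)$ be the point with $h=\delta$ and $y=y(B)+it\,y(\theta)$. For small $\delta\ge0$ and $t>0$ it lies in $T_C$ in the first case, and it is a $C$-regular point of $N_\RR+i\Theta$ in the second. For $\delta>0$ the curve $z_\delta$ starts in $\Pi$, and all $q_S$ have positive real part along it. So $\sigma^C=\sigma^\fa$ along this curve. Fix $t>0$ and let $\delta\to0$. If $n_S>0$, the mass of $S$ tends to zero. This contradicts continuity of $\sigma^C$ at $z_0(t)$.

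So $\partial\Pi\cap\fa$ has codimension at least two, and its complement in $\fa$ lies in $\Pi$. Suppose that $B\in\partial\Pi\cap\fa$. Take a small general vector $\theta$ in a chamber $C$, so that $B\pm\theta\in\Pi$. There are points $B_j\to B$ such that the segments $[B_j-\theta,B_j+\theta]$ lie in $\Pi$. The families $\sigma^C$, $\sigma^\fa$ and $\sigma^{-C}$ glue to a continuous family on $T_C\cup\Pi\cup T_{-C}$. This set contains the discs $\{B_j+\zeta\theta:|\zeta|\le1\}$ and the limit of their boundary circles. So $\kappa$ is bounded on these circles, and by Lemma \ref{maximum} it is bounded at the points $B_j$. But $q_S(B_j)\to0$ for some $S$, a contradiction.
\end{proof}

\subsection{The covering}

For an alcove $\fa$ let $U_\fa$ be the set of points $B+iH$ with the following property: for every hyperplane $\{\alpha=b\}$ of $\cH$ with $\alpha(H)=0$, the point $B$ lies in the same open half-space as $\fa$. The sets $U_\fa$ are open subsets of $\Nreg$. They cover it, as one sees by choosing $\fa$ with $B\in\overline\fa$.

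For a face $\Theta$ we have $U_\fa\cap(N_\RR+i\Theta)=\fa_\Theta+i\Theta$, where $\fa_\Theta\supset\fa$ is open and convex. For $B\in\fa_\Theta$ the space $B+\operatorname{span}\Theta$ lies in no hyperplane of $\cH$, so it meets some alcove. By Proposition \ref{alcove} and Lemma \ref{faces}, all points of $\fa_\Theta+i\Theta$ are $C$-regular whenever $\Theta\subset\overline C$. The extensions of the families $\Phi_{\fa,C}\,\sigma^C$ to this convex set agree near $\fa$, so they agree on all of it. Therefore they glue to a continuous family $s_\fa$ of stability conditions on $D_\fa$, parametrized by $U_\fa$, with charges $Z_z$.

Every ball in $U_\fa\cap U_\fb$ meets some $T_C$, so on this ball
\begin{equation}\label{transition}
s_\fb=\Phi_{\fb,C}\,\Phi_{\fa,C}^{-1}\,s_\fa .
\end{equation}

We now lift to $\CC$. The lifted bundles of Lemma \ref{witt} are again tilting generators. Indeed, their endomorphism algebras have finite global dimension, so they generate admissible subcategories, whose orthogonals vanish by Nakayama's lemma. So the functors $\Phi_{\fa,C}$ lift to equivalences over $W(k)$ that commute with reduction and preserve supports in $Y$. Their geometric generic fibres preserve $Z_z$ and commute with the construction of Lemma \ref{lift}. Hence we obtain equivalences $\Phi_{\fa,C}$ and families $s_\fa$ over $\CC$, and (\ref{transition}) still holds.

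Let $\widetilde\Omega\subset\Stab(X)$ be the union of the images of all $\Psi s_\fa$, where $\Psi:D_\fa\to D(X)$ is a composition of the functors $\Phi_{\fb,C}^{\pm1}$. These stability conditions have the full support property, since over $k$ they have the support property for the whole Grothendieck group. By (\ref{transition}), over a ball in $U_\fa$ the set $\widetilde\Omega$ is the union of the sections $\Psi s_\fa$ with this one $\fa$. Any two of these sections are equal or disjoint. So $\widetilde\Omega\to\Nreg$ is a covering, and $\widetilde\Omega$ is open and closed in the preimage of $\Nreg$. Autoequivalences of $D(X)$ preserving all $Z_z$ act transitively on its fibres.

Thus $\Omega$ is a component of $\widetilde\Omega$. It covers the connected space $\Nreg$, and its stabilizer acts transitively on the fibres. Tensoring by a line bundle preserves the family $\sigma_z$, so it preserves $\Omega$, and it acts on $\Nreg$ by translation. This proves (1). Assertions (2) and (3) hold because $s_\fa$ restricts to $\Phi_{\fa,C}\,\sigma^C$ on $T_C$, and at real points all its phases are integers. \qed

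\begin{thebibliography}{LMPSZ}

\bibitem[AP]{AP} D. Abramovich, A. Polishchuk, Sheaves of t-structures and valuative criteria for stable complexes, \emph{J. Reine Angew. Math.} {\bf 590} (2006).

\bibitem[ABM]{ABM} R. Anno, R. Bezrukavnikov, I. Mirkovi\'c, Stability conditions for Slodowy slices and real variations of stability, \emph{Mosc. Math. J.} {\bf 15} (2015).

\bibitem[BK]{BK} R. Bezrukavnikov, D. Kaledin, Fedosov quantization in positive characteristic, \emph{J. Amer. Math. Soc.} {\bf 21} (2008).

\bibitem[BL]{BL} R. Bezrukavnikov, I. Losev, Etingof conjecture for quantized quiver varieties, arXiv:1309.1716.

\bibitem[BPW]{BPW} T. Braden, N. Proudfoot, B. Webster, Quantizations of conical symplectic resolutions I: local and global structure, \emph{Ast\'erisque} {\bf 384} (2016).

\bibitem[Br1]{Br1} T. Bridgeland, Stability conditions on triangulated categories, \emph{Ann. of Math.} {\bf 166} (2007).

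\bibitem[Br2]{Br2} T. Bridgeland, Stability conditions and Kleinian singularities, \emph{Int. Math. Res. Not.} (2009).

\bibitem[Ch]{Ch} Y. Cheng, A remark on the full support property, arXiv:2608.14540.

\bibitem[CF]{CF} Y. Cheng, S. Feyzbakhsh, Stability conditions on threefolds, arXiv:2607.04788.

\bibitem[Ik]{Ik} A. Ikeda, Mass growth of objects and categorical entropy, \emph{Nagoya Math. J.} {\bf 244} (2021).

\bibitem[Ka]{Ka} D. Kaledin, Derived equivalences by quantization, \emph{Geom. Funct. Anal.} {\bf 17} (2008).

\bibitem[KT]{KT} D. Kubrak, R. Travkin, Resolutions with conical slices and descent for the Brauer group classes of certain central reductions of differential operators in characteristic $p$, arXiv:1611.08340.

\bibitem[La]{La} A. Langer, Bridgeland stability conditions on normal surfaces, \emph{Ann. Mat. Pura Appl.} {\bf 203} (2024).

\bibitem[Li]{Li} C. Li, A remark on stability conditions on smooth projective varieties, arXiv:2601.22994.

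\bibitem[LLL+]{LLL} C. Li, Zh. Liu, Zi. Liu, E. Macr\`i, A. Perry, P. Stellari, X. Zhao, Stability conditions and moduli spaces on projective families, arXiv:2607.28411.

\bibitem[LLPZ]{LLPZ} C. Li, Zh. Liu, A. Perry, X. Zhao, Generalized Bogomolov--Gieseker inequalities via Frobenius, arXiv:2610.18595.

\bibitem[LMPSZ]{LMPSZ} C. Li, E. Macr\`i, A. Perry, P. Stellari, X. Zhao, Stability conditions on products of curves and Hilbert schemes of surfaces, preprint (2025).

\bibitem[Liu]{Liu} Y. Liu, Stability conditions on product varieties, \emph{J. Reine Angew. Math.} {\bf 770} (2021).

\bibitem[Lo1]{Lo1} I. Losev, Isomorphisms of quantizations via quantization of resolutions, \emph{Adv. Math.} {\bf 231} (2012).

\bibitem[Lo2]{Lo2} I. Losev, Wall-crossing functors for quantized symplectic resolutions: perversity and partial Ringel dualities, arXiv:1604.06678.

\bibitem[Na]{Na} Y. Namikawa, Poisson deformations and birational geometry, \emph{J. Math. Sci. Univ. Tokyo} {\bf 22} (2015).

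\bibitem[Po]{Po} A. Polishchuk, Constant families of t-structures on derived categories of coherent sheaves, \emph{Mosc. Math. J.} {\bf 7} (2007).

\bibitem[Sch]{Sch} B. Schmidt, Counterexample to the generalized Bogomolov--Gieseker inequality for threefolds, \emph{Int. Math. Res. Not.} (2017).

\end{thebibliography}

\end{document}
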